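\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cx}{\mathbb{C}}
\newcommand{\ol}{\overline}
\newcommand{\dbar}{\ol\partial}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[A Nirenberg-Treves Condition and Closed Range]{A Nirenberg-Treves Condition and the Closed Range Property for the $\dbar$-Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on an arbitrary smoothly bounded domain in $\cx^n$, closed range of $\dbar$ in degree $(0,q)$ forces a condition of Nirenberg-Treves type: the $q$-th eigenvalue of the Levi form cannot change sign along its characteristic curves. Nothing is assumed about the order to which the Levi form degenerates. It follows that this eigenvalue can change sign only across the Levi core. When the core is nowhere dense and does not disconnect any boundary component, we obtain converses of the known existence theorems. The operator $\dbar$ has closed range in all degrees if and only if the domain is an annulus between pseudoconvex domains, and if the boundary is connected, closed range of $\dbar$ or $\dbar_b$ on functions is equivalent to pseudoconvexity. The hypothesis on the core cannot be dropped: for each $n\geq3$ there is a non-pseudoconvex domain with connected real-analytic boundary on which $\dbar$ has closed range in every degree.
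\end{abstract}

\maketitle

\section{Introduction}

By H\"ormander's theorem \cite{Hor65}, the $L^2$ Dolbeault cohomology of a bounded pseudoconvex domain in $\cx^n$ vanishes in positive degrees. On other domains the cohomology may well be infinite dimensional, and the basic question is whether $\dbar$ has closed range. This property is equivalent to an estimate for the canonical solution, and Hodge theory and Serre duality both depend on it.

Many sufficient conditions are known. They include condition $Z(q)$ \cite{Hor65,FoKo72}, Ho's weak $q$-convexity \cite{Ho91}, and the weak $Z(q)$ condition of Harrington and Raich \cite{HaRa15}. Shaw \cite{Sha85a,Sha10} proved closed range on an \emph{annulus} $\Omega_1\setminus\ol{\Omega_2}$ whose \emph{envelope} $\Omega_1$ and \emph{hole} $\Omega_2$ are pseudoconvex. Chakrabarti and Harrington \cite{ChHa18} proved closed range in degree $q$ when the envelope is weakly $q$-convex and the hole is weakly $(n-q)$-convex with $\mathcal C^{1,1}$ boundary. They observe that such hypotheses are not biholomorphically invariant, and they ask for the widest admissible convexity conditions. All of the conditions just listed have one feature in common. If $\lambda_1\leq\dots\leq\lambda_{n-1}$ are the eigenvalues of the Levi form, then $\lambda_q$ does not change sign on any component of the boundary.

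Far less is known about necessary conditions. Laurent-Thi\'ebaut and Shaw \cite{LaSh13} showed that on a bounded Lipschitz domain with connected complement, the cohomology in degree $n-1$ is either zero or non-Hausdorff. In $\cx^2$, closed range therefore characterizes pseudoconvexity among such domains. Fu, Laurent-Thi\'ebaut and Shaw \cite{FLS17} characterized annuli between pseudoconvex domains in every dimension, but they assume that the cohomology \emph{vanishes} in degrees $1\leq q\leq n-2$. The argument in degree $n-1$ rests on the Hartogs phenomenon and does not apply in lower degrees. Harrington and Raich \cite{HaRa19} obtained necessary conditions for a family of estimates stronger than closed range. To our knowledge, it has remained open whether closed range by itself forces any form of pseudoconvexity when $n\geq3$.

In this paper we give a necessary condition which is valid for every smoothly bounded domain and in every degree. Where $\lambda_q$ is the only eigenvalue that can vanish, its eigenline defines a family of characteristic curves. We show that closed range in degree $q$ prevents $\lambda_q$ from changing sign along these curves (Theorem~\ref{thm:P}). This is an analogue of condition $(P)$ of Nirenberg and Treves \cite{NiTr63}. As in their theorem, the change of sign may be of infinite order, or may be spread over a long arc. We deduce that the regions $\{\lambda_q>0\}$ and $\{\lambda_q<0\}$ must be separated by a subset of the Levi core of Dall'Ara and Mongodi \cite{DaMo23}. If the core is thin, then Shaw's annuli are the only domains with closed range in all degrees (Theorem~\ref{thm:all}). We also show that there are exceptions when the core is not thin (Theorem~\ref{thm:example}). We do not classify these exceptions, and we do not claim that our necessary condition is sufficient in general.

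The proof has three steps. First we integrate closed $(0,q-1)$-forms over $(q-1)$-dimensional discs, following Andreotti and Norguet \cite{AnNo66}. This produces functions on a domain in the space of discs which are holomorphic up to a smooth error. The use of such a transformation to shift both the Levi signature and the degree is familiar from the work of Kashiwara and Schapira \cite{KaSc85}. Next we use peaking forms, of the kind found in \cite{Hor65,AFN81,Hor04}, to show that closed range yields a form whose transform is singular above every point of $\{\lambda_q>0\}$. Finally we show that the singularities propagate along characteristic curves, by a Hopf barrier and Bony's invariance argument \cite{Bon69}. This last step is related to the propagation theorems of Tr\'epreau \cite{Tre90} and Tumanov \cite{Tum94} for CR functions. Since the transform cannot be singular above a point where $\lambda_q<0$, no characteristic curve reaches such a point.

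\section{Preliminaries and Statement of Results}

Throughout, $\Omega\subset\cx^n$, $n\geq2$, is a bounded domain with $\mathcal C^\infty$ boundary, $\rho\in\mathcal C^\infty(\cx^n)$ is a defining function, and $1\leq q\leq n-1$. We write $\Omega=\Omega_1\setminus\ol{\Omega_2}$, where the hole $\Omega_2$ is the (possibly empty) union of the bounded components of $\cx^n\setminus\ol\Omega$. The components of $b\Omega$ are $b\Omega_1$ and the boundaries of the components of $\Omega_2$. Since the complex of $(p,q)$-forms is a direct sum of copies of the complex of $(0,q)$-forms, we consider only the latter.

\subsection{Levi $q$-convex domains and the Levi core}

We identify both real tangent vectors and $(1,0)$-vectors with elements of $\cx^n$. For a real function $\psi$, set
\begin{gather*}
\partial\psi(X)=\sum\psi_jX_j,\qquad H\psi(X,Y)=\sum\psi_{j\bar k}X_j\ol{Y_k},\\
Q\psi(X,Y)=\sum\psi_{jk}X_jY_k.
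\end{gather*}
The Levi form is the restriction of $H\rho$ to $T^{1,0}b\Omega=\ker\partial\rho$. We denote its kernel at $p$ by $\mathcal N_p$ and its eigenvalues by $\lambda_1\leq\dots\leq\lambda_{n-1}$, and we put $\lambda_0=-\infty$ and $\lambda_n=+\infty$.

A smoothly bounded open set is \emph{Levi $q$-convex} if $\lambda_q\geq0$ on its boundary. This is a local biholomorphic invariant of the boundary. It is implied by weak $q$-convexity, and for $q=1$ it is pseudoconvexity. Note that the hole $\Omega_2$ is Levi $(n-q)$-convex exactly when the eigenvalue $\lambda_q$ of $\Omega$ is nonpositive on $b\Omega_2$.

The following notion is due to Kohn \cite{Koh79}.

\begin{defn}
A set $S\subset b\Omega$ has \emph{positive holomorphic dimension} if for each $p\in S$ there is a nonzero $L\in\mathcal N_p$ such that $\partial\psi(L)=0$ for every smooth real function $\psi$ which vanishes on $S$ near $p$.
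\end{defn}

This property is preserved by unions and by closures. Hence there is a largest such set $\mathcal K$, and it is closed. We call $\mathcal K$ the \emph{core}. For pseudoconvex domains it is the support of the Levi core of \cite{DaMo23}. We say that the core is \emph{thin} if $M\setminus\mathcal K$ is connected and dense in $M$ for each component $M$ of $b\Omega$. This holds, for instance, when $\mathcal K$ has $(2n-2)$-dimensional Hausdorff measure zero. Here are two further criteria.

\begin{prop}\label{prop:thin}
The core is thin in each of the following cases.
\begin{enumerate}[\rm(1)]
\item $b\Omega$ is real-analytic and contains no real-analytic submanifold of real dimension $2n-2$ with positive holomorphic dimension.
\item $\dim\mathcal N_p\leq1$ everywhere, and at each point where an eigenvalue $\lambda_j$ vanishes, some iterated derivative of $\lambda_j$ along $L$ and $\ol L$ does not. Here $L$ is a local nonvanishing eigenvector field for $\lambda_j$.
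\end{enumerate}
\end{prop}

\begin{proof}
(1) Each component of $b\Omega$ has a Levi nondegenerate point, namely its farthest point from the origin. So the zero set of the Levi determinant, which contains $\mathcal K$, is a proper analytic subset of each component. Stratify it, and let $\Sigma$ be a connected stratum of dimension $2n-2$. Then $\mathcal K\cap\Sigma$ lies in the set where $\mathcal N_p$ contains a complex line tangent to $\Sigma$. This is an analytic subset of $\Sigma$, and it is proper by hypothesis. Hence $\mathcal K$ has $(2n-2)$-dimensional measure zero.

(2) Suppose $p\in\mathcal K$ and $\lambda_j(p)=0$. Near $p$, the field $L$ spans $\mathcal N$ at each point of $\mathcal K$. So if a function vanishes on $\mathcal K$ near $p$, its derivatives along $L$ and $\ol L$ do too. Starting from $\lambda_j$, we contradict the hypothesis. Thus $\mathcal K$ is empty.
\end{proof}

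\subsection{Results on the $\dbar$-problem}

Our necessary conditions do not depend on the function space. We say that $\Omega$ has a \emph{closed range property in degree $q$} if at least one of the following operators has closed range:
\begin{enumerate}[(a)]
\item $\dbar:W^s_{0,q-1}(\Omega)\to W^s_{0,q}(\Omega)$ for some $s\geq0$, where $s=0$ is the $L^2$ case;
\item $\dbar:\mathcal C^\infty_{0,q-1}(\ol\Omega)\to\mathcal C^\infty_{0,q}(\ol\Omega)$;
\item $\dbar:\mathcal C^\infty_{0,q-1}(\Omega)\to\mathcal C^\infty_{0,q}(\Omega)$, that is, $H^{0,q}(\Omega)$ is Hausdorff;
\item $\dbar_b:L^2_{0,q-1}(b\Omega)\to L^2_{0,q}(b\Omega)$.
\end{enumerate}
In (a) and (d) we use the maximal realizations.

Our first result is a converse to the closed range theorem of \cite{ChHa18}, with weak $q$-convexity replaced by its invariant counterpart.

\begin{thm}\label{thm:necessary}
Suppose that the core is thin and that $\Omega$ has a closed range property in degree $q$. Then the envelope is Levi $q$-convex and the hole is Levi $(n-q)$-convex.
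\end{thm}

Together with known existence theorems, this gives the following characterizations.

\begin{thm}\label{thm:all}
If the core is thin, the following are equivalent:
\begin{enumerate}[\rm(1)]
\item $\dbar$ has closed range in $L^2_{0,q}(\Omega)$ for all $1\leq q\leq n-1$;
\item $\dbar$ has closed range in $L^2_{0,1}(\Omega)$ and in $L^2_{0,n-1}(\Omega)$;
\item the envelope and each component of the hole are pseudoconvex.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:single}
Suppose that the core is thin.
\begin{enumerate}[\rm(1)]
\item If $b\Omega$ is connected, then $\Omega$ is pseudoconvex if and only if $\dbar$ has closed range in $L^2_{0,1}(\Omega)$, and this holds if and only if $\dbar_b$ has closed range in $L^2_{0,1}(b\Omega)$.
\item If $b\Omega$ is connected, then $H^{0,q}(\Omega)$ is Hausdorff if and only if $\Omega$ is Levi $q$-convex. In that case $H^{0,j}(\Omega)=0$ for all $j\geq q$.
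\item Let $q\geq2$, and suppose that $\dim\mathcal N_p=1$ at every zero $p$ of $\lambda_q$. Then $\dbar$ has closed range in $L^2_{0,q}(\Omega)$ if and only if the envelope is Levi $q$-convex and the hole is Levi $(n-q)$-convex.
\end{enumerate}
\end{thm}

The hypothesis on the core cannot be removed, even for real-analytic boundaries.

\begin{thm}\label{thm:example}
For $n\geq3$, let
\[
\Omega=\left\{(w,\zeta)\in\cx^{n-1}\times\cx:\ |\zeta|^2+\left(\log|w|^2\right)^2<1\right\}.
\]
Then $b\Omega$ is connected and real-analytic, $\lambda_q$ changes sign on $b\Omega$ for each $1\leq q\leq n-2$, and $\dbar$ has closed range in $L^2_{0,q}(\Omega)$ for every $q$.
\end{thm}

\subsection{Statement of the main theorem}

The results of this subsection hold for every smoothly bounded domain. Consider the open set
\[
W_q=\left\{p\in b\Omega:\ \lambda_{q-1}<\min(\lambda_q,0)\ \text{ and }\ \lambda_{q+1}>\max(\lambda_q,0)\right\}.
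\]
It contains every zero $p$ of $\lambda_q$ with $\dim\mathcal N_p=1$. On $W_q$ the eigenvalue $\lambda_q$ is simple, so its eigenlines form a smooth complex line bundle $\mathcal E\subset T^{1,0}b\Omega$. A \emph{characteristic curve} is a piecewise smooth curve in $W_q$ which is tangent to $\mathcal E$.

\begin{thm}\label{thm:P}
If $\Omega$ has a closed range property in degree $q$, then no characteristic curve joins a point where $\lambda_q>0$ to a point where $\lambda_q<0$.
\end{thm}

The global consequence of this condition is the following.

\begin{thm}\label{thm:core}
If $\Omega$ has a closed range property in degree $q$, then there is a partition $b\Omega=U_+\cup S\cup U_-$ with $U_\pm$ open, such that
\[
\{\lambda_q>0\}\subset U_+,\qquad\{\lambda_q<0\}\subset U_-,\qquad S\subset\mathcal K\cap\{\lambda_q=0\}.
\]
\end{thm}

We will use the classical extension theorem of Hartogs and Levi (see \cite[Chapter II]{Ran86}) in the following form. If the Levi form of a smooth hypersurface $\{\varrho=0\}$ has a negative eigenvalue at $p$, then every function holomorphic on $\{\varrho<0\}$ near $p$ extends holomorphically across $p$.

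\section{Approximation by Closed Forms}

Let $Z$ be the Fr\'echet space of smooth $\dbar$-closed $(0,q-1)$-forms on $\Omega$. Closed range enters our argument only through the next lemma.

\begin{lem}\label{lem:approx}
Suppose that $\Omega$ has a closed range property in degree $q$. For each compact $K\subset\Omega$ and each integer $l\geq0$ there are $C$ and $l'$ such that for every $u\in\mathcal C^\infty_{0,q-1}(\cx^n)$ there is an $f\in Z$ with
\[
\norm{u-f}_{\mathcal C^l(K)}\leq C\norm{\dbar u}_{\mathcal C^{l'}(\ol\Omega)}.
\]
\end{lem}

\begin{proof}
In cases (b) and (c) this is the open mapping theorem.

In case (a), the equation $\dbar v=\dbar u$ has a solution with $\norm{v}_{L^2}\leq C\norm{\dbar u}_{W^s}$. We may take $v$ to be the solution of least $L^2$ norm. Then $\vartheta v=0$, where $\vartheta$ is the formal adjoint of $\dbar$, so $(\dbar\vartheta+\vartheta\dbar)v=\vartheta\dbar u$. By interior elliptic estimates, $f=u-v$ has the required property.

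In case (d), there is a form $h$ on $b\Omega$ with $\dbar_bh=\dbar_bu$ and $\norm{h}_{L^2(b\Omega)}\leq C\norm{\dbar u}_{\mathcal C^0(\ol\Omega)}$. Let $B_j(\zeta,z)$ be the part of the Bochner-Martinelli-Koppelman kernel of type $(0,j)$ in $z$, with $B_{-1}=0$. On $\Omega$ we have (see \cite[Chapter IV]{Ran86})
\[
u=\int_{b\Omega}u\wedge B_{q-1}-\int_\Omega\dbar u\wedge B_{q-1}-\dbar\int_\Omega u\wedge B_{q-2}.
\]
Set $f=\int_{b\Omega}(u-h)\wedge B_{q-1}-\dbar\int_\Omega u\wedge B_{q-2}$. Since $\dbar_zB_{q-1}=\pm\dbar_\zeta B_q$ off the diagonal and $u-h$ is weakly $\dbar_b$-closed, $f$ lies in $Z$. The difference
\[
u-f=\int_{b\Omega}h\wedge B_{q-1}-\int_\Omega\dbar u\wedge B_{q-1}
\]
satisfies the stated estimate.
\end{proof}

\section{An Integral Transform}

\subsection{The space of discs}

Put $d=q-1$. Let $\mathcal P$ be the complex vector space of holomorphic polynomial maps $c:\cx^d\to\cx^n$ of degree at most two. Fix $r>0$, and let $\mathbb B_r$ be the ball of radius $r$ in $\cx^d$. Let $\mathcal U\subset\mathcal P$ be the open set of maps $c$ such that the function $\rho\circ c$
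\begin{itemize}
\item has negative definite real Hessian on $\ol{\mathbb B_r}$,
\item has a critical point $\xi(c)\in\mathbb B_{r/2}$, and
\item is negative on the shell $\{r/2\leq|\xi|\leq r\}$.
\end{itemize}
The point $\xi(c)$ is the unique maximum of $\rho\circ c$ on $\ol{\mathbb B_r}$, and it depends smoothly on $c$. Define
\begin{gather*}
\pi(c)=c(\xi(c)),\qquad\rho^*(c)=\rho(\pi(c)),\\
\Omega^*=\{c\in\mathcal U:\rho^*(c)<0\},\qquad M^*=\{c\in\mathcal U:\rho^*(c)=0\}.
\end{gather*}
Because $\xi(c)$ is a critical point, we have
\begin{equation}\label{eq:drho}
\partial\rho^*(e)=\partial\rho\bigl(e(\xi(c))\bigr),\qquad e\in\mathcal P.
\end{equation}
In particular $M^*$ is a smooth hypersurface. If $c\in\Omega^*$, then the disc $c(\ol{\mathbb B_r})$ lies in $\Omega$. If $c\in M^*$, then it lies in $\Omega$ except for the point $\pi(c)\in b\Omega$. In the latter case
\[
V_c=c'(\xi(c))\,\cx^d
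\]
is a $d$-dimensional subspace of $T^{1,0}_{\pi(c)}b\Omega$ on which the Levi form is negative definite.

Choose $\chi\in\mathcal C^\infty_0(\mathbb B_r)$ equal to $1$ near $\ol{\mathbb B_{r/2}}$. Write $d\xi=d\xi_1\wedge\dots\wedge d\xi_d$, and let $E(c,\xi)=c(\xi)$, which is a holomorphic map. For a smooth $(0,d)$-form $f$ on $\Omega$, integration in $\xi$ defines
\[
Rf=\int_{\mathbb B_r}\chi\,E^*f\wedge d\xi,\qquad Tf=\int_{\mathbb B_r}\dbar\chi\wedge E^*f\wedge d\xi.
\]
Here $Rf$ is a smooth function on $\Omega^*$. On the other hand, $Tf$ involves only the values of $f$ on the images of the shell, so it is a smooth $(0,1)$-form on all of $\mathcal U$. Integration over the fibers commutes with $\dbar$. Hence for $f\in Z$ we have
\[
\dbar Rf=Tf\ \text{ on }\Omega^*,\qquad\dbar Tf=0\ \text{ on }\mathcal U.
\]
When $q=1$, these definitions mean that $\mathcal U=\cx^n$, $\Omega^*=\Omega$, $Rf=f$ and $Tf=0$.

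Let $f\in Z$ and $c\in M^*$. Choose a smooth solution of $\dbar g=Tf$ near $c$. Then $Rf-g$ is holomorphic on $\Omega^*$ near $c$. We call $c$ \emph{regular} for $f$ if this function extends holomorphically across $c$, and \emph{singular} otherwise. This does not depend on the choice of $g$. The singular points form a closed subset of $M^*$.

\subsection{Existence of singular forms}

\begin{prop}\label{prop:singular}
If $\Omega$ has a closed range property in degree $q$, then there is an $f\in Z$ for which every $c\in M^*$ with $\lambda_q(\pi(c))>0$ is singular.
\end{prop}

\begin{proof}
Fix such a point $c$. It suffices to prove that the forms for which $c$ is regular make up a meager subset of $Z$. Indeed, Baire's theorem then gives one form which is singular at a countable dense set of such points, and its singular set is closed.

\smallskip
\emph{Step 1: peaking forms.} Put $p=\pi(c)$ and $\xi_0=\xi(c)$. Choose $\nu\in\cx^n$ with $\partial\rho(\nu)=1$ at $p$. Let $B$ be a linear isometry of $\cx^{n-q}$ onto the sum of the positive eigenspaces of the Levi form at $p$. This sum meets $V_c$ only in $0$, so
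\[
y=(\sigma,\tau,\zeta)\longmapsto c(\xi_0+\sigma)+\tau\nu+B\zeta
\]
defines holomorphic coordinates near $p$. Let $P(\zeta)=Q\rho(B\zeta,B\zeta)$, with $Q\rho$ evaluated at $p$. By Taylor's formula there is an $A>1$ such that, for small $y$,
\[
\rho\geq\Re\bigl(2\tau+P(\zeta)\bigr)+\tfrac12\lambda_q(p)|\zeta|^2-(A-1)\left(|\sigma|^2+|\tau|^2\right).
\]
Set
\[
\varphi=2\tau+A\tau^2+P(\zeta)-A|\sigma|^2.
\]
Since $\Re\tau^2=2(\Re\tau)^2-|\tau|^2$ and $2\Re\tau=\rho+O(|y|^2)$, we obtain
\[
\Re\varphi\leq\rho+A\rho^2-\tfrac12\lambda_q(p)|\zeta|^2-|\sigma|^2-|\tau|^2+O(|y|^4).
\]
Therefore $\Re\varphi\leq-a_0|y|^2$ on $\ol\Omega$ near $p$, for some $a_0>0$. Let $\kappa_1(\sigma)$ and $\kappa_2(\tau,\zeta)$ be nonnegative cutoff functions with small supports, equal to $1$ near the origin. For $k\geq1$ put
\[
u_k=\kappa_1\kappa_2\,e^{k\varphi}\,d\bar\sigma_1\wedge\dots\wedge d\bar\sigma_d,
\]
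extended by zero. The function $\varphi$ is holomorphic in $(\tau,\zeta)$, so $\dbar u_k$ is supported where $d\kappa_2\neq0$. Hence there is an $\eta>0$ such that, for every $l$,
\begin{equation}\label{eq:uk}
\norm{u_k}_{\mathcal C^l(\ol\Omega)}=O(k^l),\qquad\norm{\dbar u_k}_{\mathcal C^l(\ol\Omega)}=O(e^{-\eta k}).
\end{equation}

\smallskip
\emph{Step 2: restriction to a line of discs.} Let $c_\tau=c+\tau\nu$. Recall that $c(\xi)=p$ only for $\xi=\xi_0$. So if the cutoffs have small enough support and $\varepsilon>0$ is then taken small, the following holds for $|\tau|\leq\varepsilon$. The map $c_\tau$ lies in $\mathcal U$, we have $\kappa_2(\tau,0)=1$, and $c_\tau(\ol{\mathbb B_r})$ meets the support of $u_k$ only in points with coordinates $(\sigma,\tau,0)$, at which $\chi(\xi_0+\sigma)=1$ and $d\chi=0$.

For any smooth $(0,d)$-form $f$ on $\Omega$, pull $Tf$ back by $\tau\mapsto c_\tau$, and let $g_f$ be the Cauchy transform of the result over $\{|\tau|<\varepsilon\}$. Set
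\[
h_f(\tau)=Rf(c_\tau)-g_f(\tau),\qquad|\tau|<\varepsilon,\ c_\tau\in\Omega^*.
\]
This depends linearly on $f$, and it is holomorphic if $f\in Z$. For the peaking forms we have $g_{u_k}=0$ and
\begin{equation}\label{eq:huk}
h_{u_k}(\tau)=I_k\,e^{k(2\tau+A\tau^2)},\qquad|I_k|\asymp k^{-d},
\end{equation}
since $I_k$ is a nonzero constant times the integral of $\kappa_1e^{-kA|\sigma|^2}$.

Let $\Delta=\{|\tau+a|<a\}$. On $\ol\Delta$ we have $2\Re\tau\leq-|\tau|^2/a$, while $\rho^*(c_\tau)=2\Re\tau+O(|\tau|^2)$ by \eqref{eq:drho}. So we may fix $a\in(0,\varepsilon/2)$ so small that $c_\tau\in\Omega^*$ and $\Re(2\tau+A\tau^2)<0$ for all $\tau\in\ol\Delta\setminus\{0\}$. If $c$ is regular for $f\in Z$, then $h_f$ also extends across $\tau=0$. In that case its Taylor series at $-a$ has radius of convergence greater than $a$.

\smallskip
\emph{Step 3: the contradiction.} Suppose that $c$ is regular for a nonmeager set of forms. The Taylor coefficients $\ell_j(f)$ of $h_f$ at $-a$ are continuous linear functionals on $Z$. So one of the closed, convex, balanced sets
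\[
\left\{f\in Z:\ |\ell_j(f)|\leq m\,(a+1/m)^{-j}\text{ for all }j\right\},\qquad m=1,2,\dots,
\]
is a neighborhood of zero. Consequently there are $a'>a$, a compact set $K_0\subset\Omega$, and constants $l$ and $C$, such that for every $f\in Z$ the function $h_f|_\Delta$ extends holomorphically to $\{|\tau+a|\leq a'\}$ and satisfies there
\begin{equation}\label{eq:hbound}
|h_f|\leq C\norm{f}_{\mathcal C^l(K_0)}.
\end{equation}

Choose $\eta_1\in(0,\eta]$ such that $\Re(2\tau+A\tau^2)\leq-\eta_1$ on the circle $|\tau+a|=a/2$. Define $\theta\in(0,1)$ by $a=(a/2)^\theta(a')^{1-\theta}$, and fix $t\in(0,a)$ with $2t<\theta\eta_1$. Let $K\subset\Omega$ be a compact set which contains $K_0$, the images of the shell under $c_\tau$ for $|\tau|\leq\varepsilon$, and the discs $c_\tau(\ol{\mathbb B_r})$ for $|\tau+a|=a/2$ and for $\tau=-t$. By Lemma~\ref{lem:approx} and \eqref{eq:uk}, there are $f_k\in Z$ with $\norm{f_k-u_k}_{\mathcal C^l(K)}=O(e^{-\eta k})$. Therefore
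\begin{equation}\label{eq:hfk}
h_{f_k}(\tau)=I_k\,e^{k(2\tau+A\tau^2)}+O(e^{-\eta k})\quad\text{if }|\tau+a|=a/2\text{ or }\tau=-t.
\end{equation}
Thus $h_{f_k}=O(e^{-\eta_1k})$ on $|\tau+a|=a/2$. By \eqref{eq:uk} and \eqref{eq:hbound}, $h_{f_k}=O(k^l)$ on $|\tau+a|=a'$. The three circles theorem gives $h_{f_k}=O(k^le^{-\theta\eta_1k})$ on $\ol\Delta$. But $2t<\eta$, so \eqref{eq:huk} and \eqref{eq:hfk} show that $|h_{f_k}(-t)|$ is at least a positive multiple of $k^{-d}e^{-2tk}$ for large $k$. This contradicts $2t<\theta\eta_1$.
\end{proof}

\subsection{Lifting characteristic curves}

\begin{lem}\label{lem:lift}
Let $\gamma:[0,1]\to W_q$ be a characteristic curve. If $r$ is small enough, then there are a piecewise smooth curve $t\mapsto c_t$ in $M^*$ with $\pi(c_t)=\gamma(t)$, a neighborhood $N$ of this curve in $M^*$, and a smooth complex subbundle $\mathcal D\subset T^{1,0}N$, such that:
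\begin{enumerate}[\rm(1)]
\item the curve $c_t$ is tangent to $\mathcal D$;
\item if $c\in N$ and $\lambda_q(\pi(c))\leq0$, then $H\rho^*(e,e)\leq0$ for all $e\in\mathcal D_c$;
\item if $c\in N$ and $\lambda_q(\pi(c))<0$, then $H\rho^*(e,e)<0$ for some $e\in\mathcal D_c$.
\end{enumerate}
\end{lem}

\begin{proof}
Over $W_q$, the eigenspaces of $\lambda_1,\dots,\lambda_{q-1}$ span a smooth bundle $\mathcal V$ of rank $d$. The Levi form is negative definite on $\mathcal V$, and $\mathcal V$ is orthogonal to $\mathcal E$ for both the metric and the Levi form. Choose isomorphisms $\Lambda_t:\cx^d\to\mathcal V_{\gamma(t)}$ and vectors $\nu_t$ with $\partial\rho(\nu_t)=1$ at $\gamma(t)$, both continuous and piecewise smooth in $t$. Put
\[
c_t(\xi)=\gamma(t)+\Lambda_t\xi-\tfrac12Q\rho(\Lambda_t\xi,\Lambda_t\xi)\,\nu_t,
\]
with $Q\rho$ evaluated at $\gamma(t)$. Taylor's formula gives $\rho(c_t(\xi))=H\rho(\Lambda_t\xi,\Lambda_t\xi)+O(|\xi|^3)$. By compactness, if $r$ is small then for all $t$ we have $c_t\in M^*$, $\xi(c_t)=0$ and $V_{c_t}=\mathcal V_{\gamma(t)}$.

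Let $c\in M^*$ with $\pi(c)\in W_q$, and let $L$ be a unit vector in $\mathcal E_{\pi(c)}$. There is a unique $Y_c\in V_c$ such that $H\rho(Y_c,X)=\langle L,X\rangle$ for all $X\in V_c$. We have $H\rho(L,X)=\lambda_q\langle L,X\rangle$ for all complex tangent vectors $X$. So the vector $L_c=L-\lambda_qY_c$ is Levi-orthogonal to $V_c$, and
\begin{equation}\label{eq:Lc}
H\rho(L_c,L_c)=\lambda_q\bigl(1-\lambda_qH\rho(Y_c,Y_c)\bigr).
\end{equation}
Note that $Y_c=0$ when $c=c_t$. Let $N$ be a neighborhood of the curve on which $\pi(c)\in W_q$, $L_c\neq0$, and the second factor in \eqref{eq:Lc} is positive.

For $c\in N$, write $\xi_0=\xi(c)$, and let $\mathcal D_c$ consist of all $e\in\mathcal P$ such that $e(\xi_0)\in\cx L_c$ and
\begin{equation}\label{eq:D}
Q\rho\bigl(e(\xi_0),c'(\xi_0)\sigma\bigr)+\partial\rho\bigl(e'(\xi_0)\sigma\bigr)=0\quad\text{for all }\sigma\in\cx^d.
\end{equation}
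The values $e(\xi_0)$ and $e'(\xi_0)$ can be prescribed freely. Hence $\mathcal D$ has constant rank, and $e(\xi_0)$ takes every value in $\cx L_c$. By \eqref{eq:drho}, $\mathcal D\subset T^{1,0}N$.

To prove (1), let $e=\dot c_t$. Then $e(0)=\dot\gamma(t)\in\mathcal E_{\gamma(t)}=\cx L_{c_t}$. Differentiating the identity $\partial\rho(\Lambda_t\sigma)=0$ with respect to $t$ gives
\[
Q\rho(\dot\gamma,\Lambda_t\sigma)+H\rho(\Lambda_t\sigma,\dot\gamma)+\partial\rho(\dot\Lambda_t\sigma)=0.
\]
The middle term vanishes, and what remains is \eqref{eq:D}.

For (2) and (3), let $e\in\mathcal D_c$ and $\Theta(\tau,\xi)=\rho\bigl(c(\xi)+\tau e(\xi)\bigr)$. At $(0,\xi_0)$, the derivatives $\Theta_{\tau\bar\xi_j}$ vanish because $e(\xi_0)$ is Levi-orthogonal to $V_c$, and the derivatives $\Theta_{\tau\xi_j}$ vanish by \eqref{eq:D}. As $\Theta$ is real, all of its mixed second derivatives in $\tau$ and $\xi$ vanish there. It follows that $\xi(c+\tau e)=\xi_0+O(|\tau|^2)$, and so $\rho^*(c+\tau e)=\Theta(\tau,\xi_0)+O(|\tau|^3)$. Thus
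\[
H\rho^*(e,e)=H\rho\bigl(e(\xi_0),e(\xi_0)\bigr).
\]
Now (2) and (3) follow from \eqref{eq:Lc}.
\end{proof}

\section{Proof of Theorem~\ref{thm:P}}

\subsection{A propagation lemma}

In the next lemma the Levi form is assumed to be nonpositive only \emph{off} the singular set.

\begin{lem}\label{lem:propagation}
Let $M=\{\varrho=0\}$ be a smooth real hypersurface in an open subset of $\cx^m$, and let $F\subset M$ be closed. Suppose that near each point of $M$ there is a holomorphic function $G$ on $\{\varrho<0\}$ such that $F$ is exactly the set of points across which $G$ does not extend. Let $\mathcal D\subset T^{1,0}M$ be a smooth complex subbundle such that $H\varrho(L,L)\leq0$ whenever $p\in M\setminus F$ and $L\in\mathcal D_p$. Then a piecewise smooth curve tangent to $\mathcal D$ which meets $F$ is contained in $F$.
\end{lem}

\begin{proof}
\emph{Step 1.} Let $p\in F$, and let $\psi$ be a smooth real function on $M$ near $p$ with $\psi(p)=0$ and $\psi\leq0$ on $F$. We claim that $d\psi$ annihilates $\mathcal D_p$.

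Suppose instead that $\partial\psi(L)\neq0$ at $p$ for some local section $L$ of $\mathcal D$. After an affine change of coordinates and a change of defining function, we may assume that $p=0$ and $\varrho=y-\phi(x)$, where $y=\Re z_m$ and $x$ denotes the other $2m-1$ real coordinates. We use $x$ as a coordinate on $M$ and regard $\psi$ and $L$ as functions of $x$. Replacing $\psi$ by $\psi-|x|^2$, we may assume that $\psi<0$ on $F\setminus\{0\}$. Let $D$ be a small closed ball about $x=0$ on which $\partial\psi(L)\neq0$, and put
\[
D_+=\{x\in D:\psi(x)\geq0\}.
\]
Then $D_+\cap F=\{0\}$. Since $d\psi(0)\neq0$, the origin is a limit point of $D_+$. Hence $H\varrho(L,L)\leq0$ on all of $D_+$.

Choose a smooth vector field $\nu(x)$ with $\partial\varrho(\nu)=1$. Set
\[
\omega=e^{\beta\psi}-1,\qquad\varrho_\varepsilon=\varrho-\varepsilon\omega,\qquad L_\varepsilon=L+\frac{\varepsilon\,\partial\omega(L)}{1-\varepsilon\,\partial\omega(\nu)}\,\nu.
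\]
Then $\partial\varrho_\varepsilon(L_\varepsilon)=0$, and uniformly on $D$ we have
\[
H\varrho_\varepsilon(L_\varepsilon,L_\varepsilon)=H\varrho(L,L)-\varepsilon e^{\beta\psi}\left(\beta^2|\partial\psi(L)|^2+O(\beta)\right)+O_\beta(\varepsilon^2).
\]
Fix $\beta$ large. For all small $\varepsilon>0$ this expression is negative on $D_+$. It does not depend on $y$, so every level set of $\varrho_\varepsilon$ has a negative Levi eigenvalue at its points over $D_+$.

Fix a small $h_0>0$. For $x\in D$, let $h(x)\in[0,h_0]$ be the supremum of the numbers $\eta\leq h_0$ such that $G$ can be continued analytically along the segment $\{(x,\phi(x)+t):-h_0\leq t<\eta\}$. A continuation along a compact segment persists along nearby parallel segments. So $h$ is lower semicontinuous, and $G$ extends holomorphically to the part of $\{-h_0<\varrho<h(x)\}$ over the interior of $D$. Moreover, $h(x)=0$ if and only if $x\in F$.

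In particular, $h$ has a positive lower bound on the compact set $D_+\cap bD$. Take $\varepsilon$ so small that $\varepsilon\omega<h$ on this set and $\varepsilon\omega<h_0$ on $D$. The function $h-\varepsilon\omega$ is then positive on $bD$ and on $D\setminus D_+$, and it vanishes at the origin. So it attains a minimum $\mu\leq0$ at a point $x_1\in D_+$ in the interior of $D$, and $h(x_1)<h_0$. Near the point $z_1=(x_1,\phi(x_1)+h(x_1))$, the function $G$ is holomorphic on $\{\varrho_\varepsilon<\mu\}$. The boundary of this set passes through $z_1$ and has a negative Levi eigenvalue there. By the Hartogs-Levi theorem, $G$ extends across $z_1$. This contradicts the definition of $h(x_1)$ and proves the claim.

\smallskip
\emph{Step 2.} We now follow Bony \cite{Bon69}. Let $x(t)$ be a curve tangent to $\mathcal D$ with $x(t_0)\in F$. In a real coordinate chart on $M$, let $\delta(t)=\dist(x(t),F)$ for $t$ near $t_0$. Suppose $\delta(t)>0$, and let $p\in F$ be a nearest point to $x(t)$. Step 1, applied to $\psi(x)=\delta(t)^2-|x-x(t)|^2$, shows that $x(t)-p$ is orthogonal to $\mathcal D_p$. Since $\mathcal D$ is smooth, $\dot x(t)$ lies within distance $C\delta(t)$ of $\mathcal D_p$. The function $\delta^2$ is Lipschitz, and wherever it and the curve are differentiable we get
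\[
\left|\tfrac{d}{dt}\delta(t)^2\right|=2\left|\langle\dot x(t),x(t)-p\rangle\right|\leq2C\delta(t)^2.
\]
By Gronwall's inequality, $\delta=0$ near $t_0$. So the set of $t$ with $x(t)\in F$ is both open and closed.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:P}}

Suppose that $\gamma:[0,1]\to W_q$ is a characteristic curve with $\lambda_q(\gamma(0))>0>\lambda_q(\gamma(1))$. Choose $r$, $c_t$, $N$ and $\mathcal D$ by Lemma~\ref{lem:lift}. For this $r$, let $f$ be the form given by Proposition~\ref{prop:singular}, and let $F\subset N$ be its singular set.

By the choice of $f$, we have $\lambda_q\circ\pi\leq0$ on $N\setminus F$. By Lemma~\ref{lem:lift}(2), the hypotheses of Lemma~\ref{lem:propagation} hold with $\varrho=\rho^*$ and with $G=Rf-g$ locally. Since $c_0\in F$, it follows that $c_1\in F$. But by Lemma~\ref{lem:lift}(3) the Levi form of $M^*$ has a negative eigenvalue at $c_1$, so $c_1$ is regular by the Hartogs-Levi theorem. This is a contradiction. \qed

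\section{Closed Range on Annuli}

\subsection{The core: Proof of Theorem~\ref{thm:core}}

Each compactly supported smooth section of $\mathcal E$ over $W_q$, extended by zero, is a real vector field on $b\Omega$. Let $\mathcal G$ be the group of diffeomorphisms generated by the flows of these fields. Two distinct points in the same orbit of $\mathcal G$ are joined by a characteristic curve. Define
\[
A=\mathcal G\cdot\{\lambda_q>0\},\qquad U_-=b\Omega\setminus\ol A,\qquad U_+=b\Omega\setminus\ol{U_-},\qquad S=\ol A\cap\ol{U_-}.
\]
These sets are invariant under $\mathcal G$, and $U_+$, $S$, $U_-$ partition $b\Omega$. Since $A$ is open, we have $\{\lambda_q>0\}\subset A\subset U_+$. By Theorem~\ref{thm:P}, the open set $\{\lambda_q<0\}$ is disjoint from $A$, so it lies in $U_-$. Consequently $\lambda_q=0$ on $S$.

It remains to show that $S$ has positive holomorphic dimension. Let $p\in S$. If $\dim\mathcal N_p=1$, then $p\in W_q$ and $\mathcal N_p=\mathcal E_p$. Because $S$ is invariant, each vector in $\mathcal E_p$ is tangent to a curve in $S$. So it annihilates every function which vanishes on $S$ near $p$.

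Now suppose that $\dim\mathcal N_p\geq2$. Every neighborhood of $p$ meets both $U_+$ and $U_-$, so $S$ disconnects every small ball about $p$ in $b\Omega$. Hence $S$ is not contained, near $p$, in a submanifold of $b\Omega$ of codimension two. This means that the differentials at $p$ of the real functions on $b\Omega$ which vanish on $S$ near $p$ span at most one real line. They therefore impose at most one complex linear condition on $L\in\mathcal N_p$, and this condition has a nonzero solution. \qed

\subsection{Proof of Theorem~\ref{thm:necessary}}

Let $M$ be a component of $b\Omega$. The connected set $M\setminus\mathcal K$ does not meet $S$, so it lies in $U_+$ or in $U_-$. Since it is dense in $M$, the eigenvalue $\lambda_q$ does not change sign on $M$. At the point of $M$ farthest from the origin, the Levi form of $\Omega$ is positive definite if $M=b\Omega_1$, and negative definite if $M$ bounds a component of the hole. Thus $\lambda_q\geq0$ on $b\Omega_1$ and $\lambda_q\leq0$ on $b\Omega_2$. \qed

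\subsection{Proof of Theorem~\ref{thm:all}}

Clearly (1) implies (2). If (2) holds, Theorem~\ref{thm:necessary} with $q=1$ shows that the envelope is pseudoconvex, and with $q=n-1$ it shows that the components of the hole are pseudoconvex. That (3) implies (1) is H\"ormander's theorem when the hole is empty. Otherwise it is the closed range theorem for annuli between pseudoconvex domains: see \cite{Sha10}, \cite[Theorem 2.3]{ChHa18} for $n\geq3$, and \cite{FLS17} for $n=2$. \qed

\subsection{Proof of Theorem~\ref{thm:single}}

In each part, the necessity of the geometric condition is Theorem~\ref{thm:necessary}. Sufficiency in (1) is due to H\"ormander \cite{Hor65} for $\dbar$, and to Shaw, Boas and Kohn \cite{Sha85b,BoSh86,Koh86} for $\dbar_b$. For (2), a bounded Levi $q$-convex domain with $\mathcal C^2$ boundary in $\cx^n$ is $q$-complete \cite{EaVS80,VS84}, so its cohomology vanishes in degrees $j\geq q$ by \cite{AnGr62}.

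For (3) we use the following result of Harrington and Raich \cite{HaRa15}. A smoothly bounded domain satisfies \emph{weak $Z(j)$}, $1\leq j\leq n-1$, if its complex tangent bundle carries a smooth Hermitian endomorphism $\Upsilon$ such that
\[
0\leq\Upsilon\leq I,\qquad\lambda_1+\dots+\lambda_j\geq\tr(\mathcal L\Upsilon),\qquad\tr\Upsilon\neq j,
\]
where $\mathcal L$ is the Levi form. On such a domain $\dbar$ has closed range in $L^2_{0,j}$ and in $L^2_{0,j+1}$.

Let $\Pi_m$ denote the orthogonal projection onto the span of the first $m$ Levi eigenvectors. It is smooth where $\lambda_m<\lambda_{m+1}$. For $p\in b\Omega_1$, let $m$ be the number of indices $i<q$ with $\lambda_i(p)\leq0$. By the hypothesis on $\mathcal N$, near $p$ we have $\lambda_m<\lambda_{m+1}$ and $\lambda_{m+1}+\dots+\lambda_q\geq0$. Patching these projections $\Pi_m$ with a partition of unity gives an $\Upsilon$ with $\tr\Upsilon\leq q-1$. So $\Omega_1$ satisfies weak $Z(q)$.

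Let $\mathbb B$ be a ball containing $\ol{\Omega_1}$, and put $\Omega'=\mathbb B\setminus\ol{\Omega_2}$. For $p\in b\Omega_2$, let $m$ be the larger of $q$ and the number of negative eigenvalues at $p$. Near $p$ we have $\lambda_m<\lambda_{m+1}$ and $\lambda_q+\dots+\lambda_m\leq0$. Patching gives an $\Upsilon$ on $b\Omega_2$ with $\tr\Upsilon\geq q$, and we take $\Upsilon=0$ on $b\mathbb B$. So $\Omega'$ satisfies weak $Z(q-1)$. Hence $\dbar$ has closed range in degree $q$ on both $\Omega_1$ and $\Omega'$.

Finally, let $u$ and $f=\dbar u$ be square integrable on $\Omega$, with $f$ of degree $(0,q)$. Choose $\chi\in\mathcal C^\infty_0(\Omega_1)$ equal to $1$ near $\ol{\Omega_2}$. Solve $\dbar\alpha=\dbar\chi\wedge f$ on $\mathbb B$ with $\norm{\alpha}\leq C\norm{f}$. The form $\alpha+\dbar\chi\wedge u$ is closed on $\mathbb B$, so it equals $\dbar w$ for some $w\in L^2_{0,q-1}(\mathbb B)$. Then
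\[
(1-\chi)f+\alpha=\dbar\bigl((1-\chi)u+w\bigr)\ \text{ on }\Omega_1,\qquad\chi f-\alpha=\dbar(\chi u-w)\ \text{ on }\Omega'.
\]
Both left-hand sides are exact and have norm at most $C\norm{f}$. By closed range, they have primitives of norm at most $C\norm{f}$. The sum of these primitives solves $\dbar v=f$ on $\Omega$ with $\norm{v}\leq C\norm{f}$. \qed

\section{A Domain with a Separating Core: Proof of Theorem~\ref{thm:example}}

Let $\rho=|\zeta|^2+(\log|w|^2)^2-1$. The boundary of $\Omega$ is real-analytic and diffeomorphic to $S^{2n-3}\times S^2$. At a boundary point, a vector $(X,0)$ with $X\perp w$ is complex tangential, and the value of the Levi form on it is $2|w|^{-2}|X|^2\log|w|^2$. So there are $n-2$ negative eigenvalues wherever $|w|<1$. Since there is also a strictly pseudoconvex point, $\lambda_q$ changes sign for $1\leq q\leq n-2$. The change takes place across the hypersurface $\{|w|=|\zeta|=1\}$. Along it the Levi null vectors are tangent to the spheres $\{|w|=1,\ \zeta=\text{const}\}$, in agreement with Theorem~\ref{thm:core}.

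To prove closed range, we use a variant of the tensor product argument of Chakrabarti and Shaw \cite{ChSh11}, which treats domains with corners such as the product of a disc and a spherical shell. Let $\mathbb S$ be the unit sphere of $\cx^{n-1}$, and let
\[
G=\left\{(t,\zeta)\in\cx^2:\ |\zeta|^2+\left(\log|t|^2\right)^2<1\right\}.
\]
This is a bounded pseudoconvex domain whose closure does not meet $\{t=0\}$. The map
\[
\Phi:\mathbb S\times G\to\Omega,\qquad\Phi(\sigma,t,\zeta)=(t\sigma,\zeta),
\]
is the quotient by the free circle action $(e^{i\theta}\sigma,e^{-i\theta}t,\zeta)$. It is a CR map. Its differential sends $T^{0,1}\mathbb S\oplus T^{0,1}G$, which has rank $n$, isomorphically onto $T^{0,1}\Omega$, with uniform bounds in both directions. So $\Phi^*$ identifies the $L^2$ Dolbeault complex of $\Omega$, with equivalent norms, with the circle-invariant part of the complex
\[
L^2_{0,*}(\mathbb S)\,\widehat\otimes\,L^2_{0,*}(G),\qquad\mathsf D=\dbar_b\otimes1+(-1)^{\deg}\otimes\dbar.
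\]
Here $\mathsf D$ acts in the sense of distributions.

Decompose $L^2_{0,*}(\mathbb S)$ into isotypic components under $U(n-1)$, and decompose these into eigenspaces of $\Box_b$. We obtain an orthogonal sum of finite-dimensional graded spaces $E$ of smooth forms. Each $E$ is invariant under $\dbar_b$, $\dbar_b^*$ and the circle. On $E$ the operator $\Box_b$ is a scalar $\mu_E$. By Folland's computation \cite{Fol72}, the nonzero $\mu_E$ are bounded below by some $\mu_0>0$. The projections onto the spaces $E\otimes L^2_{0,*}(G)$ commute with $\mathsf D$ and with the circle action.

Let $u$ be an invariant form such that $u$ and $f=\mathsf Du$ are square integrable, and let $u_E$ and $f_E$ be their components. If $\mu_E>0$, set
\[
v_E=\mu_E^{-1}(\dbar_b^*\otimes1)f_E.
\]
Since $\mathsf D(\dbar_b^*\otimes1)+(\dbar_b^*\otimes1)\mathsf D=\Box_b\otimes1$ and $\mathsf Df_E=0$, we have $\mathsf Dv_E=f_E$ and $\norm{v_E}\leq\mu_0^{-1/2}\norm{f_E}$.

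If $\mu_E=0$, then $\dbar_b$ vanishes on $E$. So, in a homogeneous orthonormal basis of $E$, the coefficients of $f_E$ are $\dbar$-exact forms on $G$. Let $v_E$ be the solution of $\mathsf Dv_E=f_E$ of least norm. It is invariant by uniqueness. By H\"ormander's theorem on $G$, we have $\norm{v_E}\leq C\norm{f_E}$ with $C$ independent of $E$.

The sum $v=\sum v_E$ is an invariant solution of $\mathsf Dv=f$ with $\norm{v}\leq C\norm{f}$. Hence $\dbar$ has closed range on $\Omega$ in every degree. \qed

\end{document}
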